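\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\P{{\cal P}}
\def\S{{\cal S}}
\def\la{\lambda}
\def\La{\Lambda}
\def\eps{\varepsilon}
\def\Vol{{\rm Vol}}
\def\Ent{{\rm Ent}}
\def\ent{{\rm ent}}
\def\qed{\hfill$\square$\medskip}

\begin{document}
\title{\bf Large Deviations for Random Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K\subset\R^d$ be any convex body with positive affine surface area $\Omega$, and let $K_\la$ be the convex hull of a Poisson process of intensity $\la$ on $K$. We prove a joint large deviation principle, at speed $\Omega\la^{(d-1)/(d+1)}$, for the number of vertices and the defect volume of $K_\la$, and a large deviation principle for each face number. The same results hold for i.i.d.\ samples. The rate functions depend only on $d$ and arise from an entropy minimization over stationary parabolic germ-grain models. The joint rate function is determined by one concave function of one variable, whose domain begins at Gruber's constant of best approximation. When $d\ge4$, an excess of faces of positive dimension costs nothing at this speed.
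\end{abstract}

\section{Main results}

Fix $d\ge2$ and a convex body $K\subset\R^d$ of volume one. No smoothness is assumed. Write $K_\la$ for the convex hull of a Poisson process of intensity $\la$ on $K$, $f_k(K_\la)$ for its number of $k$-faces, and $D_\la:=\la\Vol(K\setminus K_\la)$ for its normalized defect volume. The affine surface area of $K$ is $\Omega:=\int_{\partial K}\kappa^{1/(d+1)}$, where $\kappa$ is the generalized Gauss curvature. We assume throughout that $\Omega>0$ and put
\[
\beta:=\frac{d-1}{d+1},\qquad M:=M_\la:=\Omega\la^\beta .
\]

The asymptotic theory of random polytopes begins with R\'enyi and Sulanke \cite{RS}. By a theorem of Sch\"utt \cite{Sch}, the means of $f_0(K_\la)$ and $D_\la$ are asymptotic to a dimensional constant times $M$. Gaussian fluctuations were established for smooth bodies by Reitzner \cite{Re}, for polytopes by B\'ar\'any and Reitzner \cite{BR}, and for all planar bodies by Pardon \cite{Pa}; see also \cite{Th}. Exact variance asymptotics were obtained from germ-grain scaling limits, in \cite{SY,CSY,CY1} for smooth bodies and by Calka and Yukich \cite{CY2} for simple polytopes.

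These results concern deviations much smaller than the mean. They do not give the probability that $K_\la$ has half its usual number of vertices, or misses twice its usual volume. Upper bounds for such probabilities are known for balls and other smooth bodies \cite{Vu,CS,GT}. To our knowledge, a large deviation principle has not been available even for the disc. We prove one in every dimension and for every body with $\Omega>0$.

Recall that random vectors $Y_\la$ satisfy a large deviation principle (LDP) with speed $M$ and lower semicontinuous rate function $I$ if, for all Borel sets $B$, the lower and upper limits of $M^{-1}\log\PP[Y_\la\in B]$ lie between $-\inf_{{\rm int}B}I$ and $-\inf_{\overline B}I$. The rate function is good if its level sets are compact. The constants $c_0,\dots,c_{d-1}\in(0,\infty)$ below are the face intensities of the parabolic scaling limit, defined in Section 2.

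\begin{theo}\label{T1}
As $\la\to\infty$, the pair $M^{-1}(f_0(K_\la),D_\la)$ satisfies an LDP on $[0,\infty)^2$ with speed $M$ and a good convex rate function $I$ which depends only on $d$. The only zero of $I$ is $(c_0,c_0)$.
\end{theo}

The next result describes $I$. Gruber \cite{Gr} proved that if $\partial K$ is $C^2$ with positive curvature, then the least volume missed by an inscribed polytope with at most $n$ vertices is asymptotic to
\begin{equation}\label{gruber}
u_*\,\Omega^{1/\beta}n^{-2/(d-1)},\qquad u_*:=\tfrac12\,{\rm del}_{d-1},
\end{equation}
where ${\rm del}_{d-1}>0$ is the Delone triangulation number. Let $I_0(x):=\inf_yI(x,y)$ and $I_V(y):=\inf_xI(x,y)$ be the rate functions of $f_0(K_\la)/M$ and $D_\la/M$.

\begin{theo}\label{T2}
There is a concave non-decreasing function $\sigma$, equal to $-\infty$ on $[0,u_*)$, finite on $(u_*,\infty)$, and with $\sigma_\infty:=\sup\sigma<\infty$, such that
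\begin{equation}\label{form}
I(x,y)=y+\beta^{-1}x\log x-x\,\sigma\big(x^{2/(d-1)}y\big),\qquad x>0,
\end{equation}
while $I(0,y)=\infty$. Moreover,
\begin{align*}
I_0(x)&\sim u_*x^{-2/(d-1)}, &&x\to0,\\
I_0(x)&=\beta^{-1}x\log x-\sigma_\infty x+o(x), &&x\to\infty,\\
I_V(y)&\sim\tfrac{d+1}2\,(u_*/y)^{(d-1)/2}\log(1/y), &&y\to0,\\
I_V(y)&=y-\beta^{-1}e^{\beta\sigma_\infty-1}+o(1), &&y\to\infty.
\end{align*}
\end{theo}

For $d\le3$ the whole $f$-vector is an affine function of $f_0$, so Theorem \ref{T1} covers it. From dimension four on, the remaining face numbers behave differently.

\begin{theo}\label{T3}
Let $d\ge4$ and $1\le k\le d-1$. Then $f_k(K_\la)/M$ satisfies an LDP on $[0,\infty)$ with speed $M$ and a convex non-increasing rate function $I_k$ which depends only on $d$ and $k$. We have $0<I_k<\infty$ on $(0,c_k)$ and $I_k=0$ on $[c_k,\infty)$.
\end{theo}

\begin{theo}\label{T4}
Theorems \ref{T1} and \ref{T3} hold, with the same rate functions, for the convex hull of $n$ independent uniform points of $K$, with $n$ in place of $\la$.
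\end{theo}

\noindent{\em Remarks.} (i) {\em Concentration.} For every $\eps>0$, the probability that $f_0(K_\la)/M$ or $D_\la/M$ differs from $c_0$ by more than $\eps$ is at most $e^{-c(\eps)M}$ for large $\la$. The order of this exponent is optimal. For deviations proportional to the mean, the bounds in \cite{Vu,CS,GT} have a smaller power of $\la$ in the exponent.

\medskip
\noindent(ii) {\em Random and best approximation.} By \eqref{form}, $I(x,y)\ge y-C$. Compare this with the behavior of $I_0$ near zero. For each $\eps>0$ and all small $x$, it follows that, conditionally on $f_0(K_\la)\le xM$,
\[
D_\la\le(1+\eps)\,u_*x^{-2/(d-1)}M
\]
with probability tending to one. For smooth $K$ this is within a factor $1+\eps$ of the optimum \eqref{gruber}. Thus a random polytope conditioned to have few vertices is nearly a best approximating polytope.

\medskip
\noindent(iii) {\em Upper tails of face numbers.} The vanishing of $I_k$ is caused by microscopic clusters in the shape of cyclic polytopes. Section 5.6 shows that for $d\ge4$, $k\ge1$ and every $\gamma>0$,
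\begin{equation}\label{anom}
\PP[f_k(K_\la)\ge\gamma M]\ge\exp(-C_\gamma M^{1/s}\log M),\qquad s:=\min(k+1,\lfloor d/2\rfloor)\ge2 .
\end{equation}

\noindent(iv) {\em Method and related work.} The parabolic model is that of \cite{SY,CSY}. As in \cite{CY1,CY2}, we reach it through local scaling transforms. Here it must be run on arbitrary stationary input, because a rare event changes the local law of the sample. Specific entropy is a classical tool for large deviations of point processes \cite{GZ}, and adding points to restore locality is an idea used for lower tails in \cite{HJT}. The main new steps are a bound on deep vertices (Lemma \ref{deep}), a way of gluing pieces of convex hulls without creating too many faces (Section 5), and a scaling argument which captures the upper tail of the volume (Section 6.1).

\medskip
\noindent(v) {\em Limitations.} Bodies with $\Omega=0$, including the polytopes of \cite{CY2}, live on other scales and are not treated. We have no closed form for $\sigma$, and we do not claim that \eqref{anom} is sharp.

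\medskip
Section 2 states a variational principle from which the theorems follow. Section 3 collects the geometric tools. Sections 4 and 5 prove the two halves of the variational principle, and Section 6 deduces the main results. Three lemmas are proved in the Appendix. Constants $c,C$ may depend on $d$ and $K$, and may change from line to line.

\section{General results}

\noindent{\bf 2.1. The parabolic germ-grain model.} We use coordinates $(v,h)\in\R^{d-1}\times\R$ for the point $(v,h+|v|^2/2)$ of $\R^d$. In these coordinates volume is $dv\,dh$, the set $\{h\ge0\}$ is a solid paraboloid, and translations in $v$ or $h$ are affine maps of $\R^d$. The open half-space below a non-vertical hyperplane has the form
\[
\{h<\varphi(v)\},\qquad \varphi(v)=a-|v-v_0|^2/2 .
\]
We call it the {\em grain} with apex $(v_0,a)$ and height $a$. Put $\La_r:=[0,r)^{d-1}$.

Let $\omega\subset\{h\ge0\}$ be locally finite. A grain is {\em empty} if it contains no point of $\omega$. A {\em $k$-face} is a set of $k+1$ points of $\omega$ on the boundary of an empty grain, and a vertex is a $0$-face. Let $\xi_k(z,\omega)$ be the number of $k$-faces containing $z$, divided by $k+1$. Let $b(v,\omega)$ be the supremum of $\varphi(v)$ over all empty grains. If the law $P$ of $\omega$ is stationary under translations in $v$, set
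\[
f_k(P):=\E\sum_{z\in\omega\cap(\La_1\times\R)}\xi_k(z,\omega),\qquad D(P):=\E\,b(0,\omega).
\]
Let $P_0$ be the law of the unit intensity Poisson process on $\{h\ge0\}$ and put $c_k:=f_k(P_0)$. These numbers and $D(P_0)$ are positive and finite \cite{SY,CSY}.

\medskip
\noindent{\bf 2.2. Entropy.} Write $\Ent(\nu|\pi)$ for relative entropy. We use three standard facts.
\begin{itemize}
\item[(E1)] $\E_\nu\Psi\le\Ent(\nu|\pi)+\log\E_\pi e^\Psi$. Optimizing over bounded continuous $\Psi$ recovers $\Ent(\nu|\pi)$.
\item[(E2)] If $\pi$ is a product measure, the relative entropies of the marginals of $\nu$ sum to at most $\Ent(\nu|\pi)$, with equality if $\nu$ is also a product.
\item[(E3)] $\log\pi(A)\ge-(\Ent(\nu|\pi)+\log2)/\nu(A)$.
\end{itemize}
The specific entropy of a stationary law $P$ is
\[
\ent(P):=\sup_{r,H>0}r^{-(d-1)}\,\Ent\big(P|_{\La_r\times[0,H]}\;\big|\;P_0|_{\La_r\times[0,H]}\big).
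\]
It is convex in $P$ and vanishes only at $P_0$. If it is finite, then $P$ is locally absolutely continuous with respect to $P_0$, so $\omega$ is a.s.\ in general position. Let $\S$ be the class of stationary laws with $\ent(P)<\infty$ and $D(P)<\infty$.

\begin{lemm}\label{bounded}
Let $P\in\S$. Almost surely, for each $z\in\omega$, the empty grains with $z$ on their boundary have bounded height, and each face lies in a $(d-1)$-face. In particular, the number $\Xi_k(z,\omega)$ of faces of dimension at most $k$ containing $z$ is at most $C\xi_k(z,\omega)$.
\end{lemm}

\noindent{\em Proof.} If the heights were unbounded, the apices would escape to infinity along some direction in $v$. Then $b(\cdot,\omega)$ would be infinite on an open half-space, whereas it is a.s.\ finite at all rational points. The hyperplanes supporting a given face therefore form a compact polyhedron. An extreme point of this polyhedron is a hyperplane through $d$ points of $\omega$. \qed

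\noindent{\bf 2.3. The variational principle.} Fix $k\in\{0,\dots,d-1\}$.

\begin{prop}\label{upper}
Let $\la\to\infty$ along a sequence. Let $A_\la$ be events with $\PP[A_\la]\ge e^{-(\alpha+o(1))M}$ on which, uniformly,
\[
f_0(K_\la)=(x+o(1))M,\quad D_\la\le(y+o(1))M,\quad f_k(K_\la)\le(\gamma+o(1))M .
\]
Then some $P\in\S$ satisfies $\ent(P)\le\alpha$, $f_0(P)=x$, $D(P)\le y$ and $f_k(P)\le\gamma$.
\end{prop}

\begin{prop}\label{lower}
Let $P\in\S$ with $f_k(P)<\infty$, and let $\eps>0$. Each of the following events has probability at least $e^{-(\ent(P)+o(1))M}$.
\begin{itemize}
\item[(a)] $|f_j(K_\la)/M-f_j(P)|\le\eps$ for all $j\le k$, and $D_\la/M\le D(P)+\eps$.
\item[(b)] $|f_k(K_\la)/M-\gamma|\le\eps$, provided that $d\ge4$, $k\ge1$ and $\gamma\ge f_k(P)$.
\end{itemize}
\end{prop}

Define
\[
J(x,y):=\inf\{\ent(P):\ P\in\S,\ f_0(P)=x,\ D(P)\le y\}
\]
and $E_\eps(x,y):=\{|f_0(K_\la)/M-x|\le\eps,\ D_\la/M\le y+\eps\}$.

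\begin{theo}\label{var}
The function $J$ is convex, and the infimum is attained whenever it is finite. For all $x,y\ge0$,
\[
\lim_{\eps\downarrow0}\liminf_{\la\to\infty}\frac{\log\PP[E_\eps(x,y)]}M=\lim_{\eps\downarrow0}\limsup_{\la\to\infty}\frac{\log\PP[E_\eps(x,y)]}M=-J(x,y).
\]
\end{theo}

\noindent{\em Proof.} Convexity holds because $f_0$ and $D$ are affine in $P$. By Proposition \ref{lower}(a), the first limit is at least $-J(x,y)$. If the second equals $-\alpha>-\infty$, apply Proposition \ref{upper} with $k=0$ along a diagonal sequence on which $\eps\to0$. This gives an admissible $P$ with $\ent(P)\le\alpha\le J(x,y)$. \qed

\section{Caps, charts and deep vertices}

We now dilate space by $\la^{1/d}$. Thus $\P$ is a unit intensity Poisson process on $L:=\la^{1/d}K$, its law is $\pi$, and its convex hull is $Q$. We write $N:=f_0(Q)$ and $D:=\Vol(L\setminus Q)$.

\medskip
\noindent{\bf 3.1. The law of the vertex set.} Let $\mu$ be the measure on finite subsets of $L$ in convex position which, on sets of $\ell$ points, is Lebesgue measure on $L^\ell$ divided by $\ell!$. We regard $N$ and $D$ as functions of such a set. By the Mecke formula,
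\begin{equation}\label{density}
\text{the vertex set of $Q$ has law }e^{-D}\mu .
\end{equation}
For $n=\la$ independent uniform points, the density with respect to $\mu$ is instead
\begin{equation}\label{bindensity}
n(n-1)\cdots(n-N+1)\,n^{-N}(1-D/n)^{n-N}.
\end{equation}

B\'ar\'any \cite{Ba} proved that $\ell$ independent uniform points of any convex body are in convex position with probability at most $(C\ell^{-2/(d-1)})^\ell$, with $C=C(d)$. Hence the $\ell$-point subsets of a convex set $B$ have $\mu$-measure at most $(C\Vol(B)\ell^{-1/\beta})^\ell$. Since $\sum_\ell(t^\ell/\ell^\ell)^{1/\beta}\le e^{t/\beta}$, we get
\begin{equation}\label{barany}
\int_{X\subset B}e^{qN(X)}\mu(dX)\le\exp\big(C(e^q\Vol B)^\beta\big),\qquad q\in\R .
\end{equation}
Both \eqref{density} and \eqref{bindensity} have density at most $e^{N-D}$. Taking $B=L$ and $q=2$ gives, in both models,
\begin{equation}\label{tight}
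\PP[N+D\ge tM]\le e^{(C-t)M},\qquad t>0 .
\end{equation}

\noindent{\bf 3.2. Caps.} A cap is the intersection of $L$ with a closed half-space. The wet part $W_T$ is the union of all caps of volume at most $T$. Let $a_T$ be the height of a grain which cuts volume $T$ from $\{h\ge0\}$. Explicitly, $a_T=\frac12((d+1)T/\kappa_{d-1})^{2/(d+1)}$, where $\kappa_{d-1}$ is the volume of the unit ball of $\R^{d-1}$. The floating body theorem of Sch\"utt and Werner \cite{SW}, valid for all convex bodies, states in our scaling that
\begin{equation}\label{wet}
\Vol(W_T)=(a_T+o(1))M\qquad\text{for fixed }T>0 .
\end{equation}
Since $\Vol(W_T)/\la$ depends only on $T/\la$, it also gives $\Vol(W_T)\le CT^{2/(d+1)}M$ for all $T$ and $\la$.

The following is a form of the economic cap covering theorem \cite{BL,BCP}. It is proved in the Appendix.

\begin{lemm}\label{cover}
For $0<T\le\la$ there are at most $CT^{-\beta}M$ pairs of convex sets $B'\subset B$, called witnesses and collectors of level $T$, with the following properties. The witnesses are pairwise disjoint and lie in $W_{2T}\setminus W_{cT}$. We have $cT\le\Vol(B')\le\Vol(B)\le CT$. Every cap with volume in $[T,2T]$ contains a witness and is contained in the corresponding collector.
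\end{lemm}

\noindent{\bf 3.3. Charts.} Fix a closed ball $B_0\subset{\rm int}K$. A {\em $\rho$-chart} is a volume preserving affine map $A$ of $\R^d$ with two properties on the window $\{|v|_\infty\le\rho,\ |h|\le\rho\}$. First, $A^{-1}L$ coincides there with $\{h\ge g(v)\}$ for some function with $|g|\le1/\rho$. Second, the upward vertical ray from each point of the window meets the interior of $A^{-1}(\la^{1/d}B_0)$. The next lemma is also proved in the Appendix.

\begin{lemm}\label{charts}
Let $R\ge1$ be fixed. There are $\rho=\rho_\la\to\infty$ and $\rho$-charts $A_1,\dots,A_m$ such that $mR^{d-1}\sim M$ and the sets $A_i(\La_R\times[-\rho,\rho])$ are pairwise disjoint. The same holds for some $R=R_\la\to\infty$ with $R_\la/\rho_\la\to0$.
\end{lemm}

We often identify a window with its image. The following hold uniformly in the charts, as $\la\to\infty$.
\begin{itemize}
\item[(F1)] A grain of bounded height $a\ge0$, with apex over $\La_R$ or at bounded distance from it, cuts from $L$ a cap which lies in the window. Its volume differs by $o(1)$ from the volume the grain cuts from $\{h\ge0\}$.
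\item[(F2)] Let $z\in L$ be a point of the window over $\La_R$ with bounded height. A cap of bounded volume containing $z$ is cut off by a grain of bounded height, whose apex is at bounded distance from $z$.
\end{itemize}
For (F1), the part of the cap inside the window stays away from the boundary of the window, and caps are connected. For (F2), a vertical or upper half-space meeting the paraboloid contains infinite volume of it, and the claim follows by compactness.

Consequently $W_T$ agrees over $\La_R$ with $\{0\le h\le a_T\}$, up to $o(1)$ in height. By \eqref{wet}, for fixed $T$ and any cube $\La''\subset\La_R$,
\begin{equation}\label{outside}
\Vol\Big(W_T\setminus\bigcup_iA_i(\La''\times[-1,a_T+1])\Big)\le\Big(a_T\big(1-|\La''|/R^{d-1}\big)+o(1)\Big)M .
\end{equation}

\noindent{\bf 3.4. Deep vertices.} A vertex of $Q$ is {\em $T$-deep} if some hyperplane supporting $Q$ at that vertex cuts off a cap of volume at least $T$. Let $N_T$ be the number of $T$-deep vertices.

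\begin{lemm}\label{deep}
For all $\eps,t>0$,
\[
\lim_{T\to\infty}\limsup_{\la\to\infty}M^{-1}\log\PP[N_T\ge\eps M,\ D\le tM]=-\infty .
\]
\end{lemm}

\noindent{\em Proof.} We may take $T=2^{j_0}$. Consider the pairs of Lemma \ref{cover} at all levels $2^j$, $j\ge j_0$. Let ${\cal I}$ be the family of those whose witness misses ${\rm int}\,Q$. Every $T$-deep vertex lies in a collector from ${\cal I}$. Witnesses of one level are disjoint, so on $\{D\le tM\}$ at most $CtM2^{-j}$ members of ${\cal I}$ have level $2^j$. Hence
\begin{equation}\label{area}
\sum_{(B',B)\in{\cal I}}\Vol(B)^\beta\le CtMT^{\beta-1}.
\end{equation}
There are at most $CT^{-\beta}M$ pairs altogether, and so at most $\exp(CT^{-\beta}M)$ possible families.

Fix a family satisfying \eqref{area}, and assign each point of the union of its collectors to one collector containing it. A set in convex position in this union splits into sets in convex position in the collectors. By \eqref{barany}, for $q>0$, the expected number of such subsets of $\P$ with at least $\eps M$ points is at most $\exp(-q\eps M+Ce^{q\beta}tMT^{\beta-1})$. Sum over the families, let $T\to\infty$, and then let $q\to\infty$. \qed

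\section{Upper bounds}

We prove Proposition \ref{upper}. Let $\nu$ be the law of $\P$ conditioned on $A_\la$, so that $\Ent(\nu|\pi)\le(\alpha+o(1))M$. Take the charts of Lemma \ref{charts} with $R\to\infty$. Let $\La^-$ be the set of points of $\La_R$ at distance at least $\sqrt R$ from its boundary. Then $m|\La^-|\sim M$.

Sample $\P$ from $\nu$, and independently choose $i\le m$ and $u\in\La^-$ uniformly. Let $\omega_\la$ be the configuration $A_i^{-1}\P\cap(\La_R\times[-\rho,\rho])$, translated horizontally by $-u$.

\medskip
\noindent{\bf 4.1. A stationary limit.} Fix $U:=(-r/2,r/2)^{d-1}\times(-H,H)$. As $i$ varies and $u$ runs through one residue class modulo $r\mathbb Z^{d-1}$ in $\La^-$, the sets $A_i(U+u)$ are disjoint. Apply (E2) and integrate over the residue classes. The relative entropy of the restriction of $\nu$ to $A_i(U+u)$, averaged over $(i,u)$, is then at most
\[
\frac{r^{d-1}\Ent(\nu|\pi)}{m|\La^-|}\le(\alpha+o(1))r^{d-1}.
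\]
The Poisson reference laws on these sets converge to $P_0|_U$ in total variation, uniformly in $(i,u)$. So (E1) gives
\begin{equation}\label{DV}
\limsup_\la\E\Psi(\omega_\la)\le\alpha r^{d-1}+\log\E_{P_0}e^\Psi
\end{equation}
for each bounded function $\Psi$ of the configuration in $U$.

We may also apply (E1) to $\Psi=q\,\omega(U){\bf 1}(\omega(U)>t)$, and let $t\to\infty$ and then $q\to\infty$. This shows that the counts $\omega_\la(U)$ are uniformly integrable. Hence, along a subsequence, $\omega_\la$ converges in distribution, for the vague topology, to a point process $\omega$ with law $P$.

The law $P$ is stationary, because $\La^-$ is asymptotically invariant under translations. By \eqref{DV} and (E1), $\Ent(P|_U\,|\,P_0|_U)\le\alpha r^{d-1}$ for every $U$. So $\omega\subset\{h>0\}$ and $\ent(P)\le\alpha$. We couple the triples $(\P,i,u)$ so that $\omega_\la\to\omega$ almost surely.

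\medskip
\noindent{\bf 4.2. Faces and volume.} By general position, each $k$-face of $\omega$ lies on the boundary of an empty grain whose closure contains no other point of $\omega$. Such a grain can be perturbed to pass through the corresponding points of $\omega_\la$ and remain empty. By (F1), these points then span a $k$-face of $Q$.

Give each vertex of $Q$ the score $\xi_k$ computed in $Q$. A given vertex lies over the unit cube of $\omega_\la$ for at most one $i$, and for a set of $u$ of measure at most one. Fatou's lemma therefore gives
\[
f_k(P)\le\liminf_\la\frac{\E_\nu f_k(Q)}{m|\La^-|}\le\gamma .
\]
Similarly, a point $(v,h)$ with $0<h<b(v,\omega)$ lies in a grain whose closure misses $\omega$. It therefore corresponds to a point of $L\setminus Q$ for large $\la$. This gives $D(P)\le y$, and so $P\in\S$. The argument for faces with $k=0$ gives $f_0(P)\le x$.

\medskip
\noindent{\bf 4.3. No vertices are lost.} Fix $T$. Let $Y_\la$ count the points of $\omega_\la$ in $[0,1]^{d-1}\times[-1,a_T+1]$ which are vertices of $Q$ and are not $T$-deep. By (F2), each is supported by an empty grain with apex in a fixed bounded set. A limit of such grains is empty for $\omega$. Thus $\limsup Y_\la$ is at most the number of vertices of $\omega$ over $[0,1]^{d-1}$. Uniform integrability gives $\limsup\E Y_\la\le f_0(P)$.

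Vertices which are not $T$-deep lie in $W_T$. Let $\La''$ be the set of points of $\La^-$ at distance more than $d$ from its boundary. The set in \eqref{outside} then has volume $o(M)$. Apply (E1) to $q$ times the number of points in this set, and let $q\to\infty$. It follows that the set contains $o(M)$ points in $\nu$-expectation. Every other vertex which is not $T$-deep is counted in $Y_\la$ for some $i$ and a set of $u$ of measure one. Therefore
\[
f_0(P)\ge x-\limsup_\la M^{-1}\E_\nu N_T .
\]
On $A_\la$ we have $N+D=O(M)$, and $\PP[A_\la]\ge e^{-(\alpha+1)M}$. By Lemma \ref{deep}, the last term tends to zero as $T\to\infty$. Hence $f_0(P)=x$. \qed

\section{Lower bounds}

We prove Proposition \ref{lower} by constructing a law $\nu$ on configurations in $L$ and applying (E3). The idea is to place independent samples of $P$ in the charts. Cutting a sample off could create many new faces among its points, so we shield each sample with a wall and a roof.

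Constants may now depend on $P$. We choose, in this order, $\delta\in(0,1/20)$, $H\ge100$, a level $T_1=2^{j_1}$ and $R$. Then we let $\la\to\infty$.

\medskip
\noindent{\bf 5.1. The construction.} Let $\La'$ be the cube obtained from $\La_R$ by removing a margin of width $\sqrt H$, and let $Z:=\La_R\times[-1,3H]$. A {\em block} consists of three independent sets of points in $Z$.
\begin{itemize}
\item {\em Sample points.} Take $\omega$ with law $P$, raise it by $4\delta$, and keep the points in $\La'\times[4\delta,3H]$.
\item {\em Wall.} Take a cubic grid in $\R^{d-1}$ with cells of diameter $\sqrt\delta/2$. For each cell $G$ contained in the $1$-neighborhood of $\partial\La'$, place a uniform point in $G\times[\delta,2\delta]$.
\item {\em Roof.} Take a cubic grid with cells of diameter $\sqrt H/2$. For each cell $G\subset\La_R$, place a uniform point in $G\times[H,2H]$.
\end{itemize}
For large $\la$ all these points lie in $A_i^{-1}L$. Put independent blocks, built from samples $\omega_1,\dots,\omega_m$, in the sets $A_iZ$. On $L\setminus\bigcup_iA_iZ$ put an independent unit intensity Poisson process, the {\em filler}. Let $\nu$ be the law of the whole configuration and $Q$ its convex hull. Wall, roof and filler points are called {\em auxiliary}.

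Call a grain $\{h<\varphi(v)\}$ {\em inner} for a block if it contains no wall or roof point of that block and $\varphi\ge4\delta$ somewhere on $\La'$.

\begin{lemm}\label{barrier}
For an inner grain, $\{\varphi\ge4\delta\}\subset\La'$ and $\varphi<3H$. The ball $\{\varphi\ge-\delta\}$ has radius at most $3\sqrt H$ and lies in the $1$-neighborhood of $\La'$.
\end{lemm}

\noindent{\em Proof.} On the half-ball $\{v+w:\ |w|\le r,\ \langle w,\nabla\varphi(v)\rangle\ge0\}$ we have $\varphi\ge\varphi(v)-r^2/2$. This half-ball contains a cell of any grid whose cells have diameter $r/2$.

If $\varphi(v)\ge4\delta$ for some $v\in\partial\La'$, the choice $r=\sqrt\delta$ puts a wall point in the grain. So the ball $\{\varphi\ge4\delta\}$, which meets $\La'$, is contained in $\La'$. If $\varphi(v)\ge3H$ for some $v\in\La'$, the choice $r=\sqrt H$ puts a roof point in the grain. Finally, the radii of $\{\varphi\ge-\delta\}$ and $\{\varphi\ge4\delta\}$ differ by at most $\sqrt{10\delta}<1$. \qed

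The lemma has two consequences for large $\la$. An inner grain cuts from $L$ a cap contained in $A_iZ$. If it contains no sample point, then lowering it by $4\delta$ gives an empty grain for the entire infinite configuration $\omega_i$.

With probability tending to one, the filler alone has convex hull containing $\la^{1/d}B_0$. We work on this event. By the second property of charts, the outer side of any hyperplane supporting $Q$ at a sample point is then a grain. This grain is inner, because sample points have height at least $4\delta$. Call a facet of $Q$ inner if its outer side is an inner grain for some block. Then {\em all vertices of non-inner facets are auxiliary}.

\medskip
\noindent{\bf 5.2. The entropy.} We use the following estimate, proved in the Appendix.

\begin{lemm}\label{add}
Let $\pi_0$ be the unit intensity Poisson law on a set of finite volume, and let $\zeta$ have law $\nu_0$. Add to $\zeta$ independent uniform points, one in each of the disjoint sets $G_1,\dots,G_n$. The resulting law $\nu_1$ satisfies
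\[
\Ent(\nu_1|\pi_0)\le\Ent(\nu_0|\pi_0)+\sum_{l}\log\frac{\E\zeta(G_l)+1}{\Vol(G_l)} .
\]
\end{lemm}

On their own box, the sample points have relative entropy at most $R^{d-1}\ent(P)$. Leaving the rest of $Z\cap A_i^{-1}L$ empty adds its volume, which is at most $5\delta R^{d-1}+C_HR^{d-2}$. The wall adds at most $C_\delta R^{d-2}$. By (E1), the expected number of sample points in a roof box is at most $C$ times its volume. Hence each of the $O(R^{d-1}H^{-(d-1)/2})$ roof points adds at most $C$. By (E2),
\begin{equation}\label{entropy}
\Ent(\nu|\pi)\le\big(\ent(P)+5\delta+CH^{-(d-1)/2}+C_{\delta,H}/R+o(1)\big)M .
\end{equation}

\noindent{\bf 5.3. Inner facets.} Call $z\in\omega_i$ {\em tall} if it lies on the boundary of an empty grain of height at least $H/2$. Call it {\em marginal} if it lies over a point within distance $10\sqrt H$ of $\partial\La'$. Sums over $z$ below range over the points of $\omega_i$ lying over $\La'$. Let $j\le k$.

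If $z$ is neither tall nor marginal, every face of $\omega_i$ containing $z$ becomes a face of $Q$. Indeed, after being raised by $4\delta$, its grain cuts off a cap which lies over $\La'$, below the roof and away from the wall.

Conversely, consider a $j$-face of an inner facet of block $i$. By Lemma \ref{barrier}, its sample points, if there are any, form a face $F$ of $\omega_i$. All its points lie over a ball of radius $3\sqrt H$. If it also has a wall point, the points of $F$ are marginal, and given $F$ there are at most $C_{\delta,H}$ choices for the auxiliary points. If it has a roof point but no wall point, the points of $F$ are tall, and given $F$ there are at most $C$ choices. Faces with no sample point are counted in the same way, starting from one wall or roof point. Put
\[
{\cal E}_i:=C\Big(\sum_{z\text{ tall}}\Xi_k(z,\omega_i)+R^{d-1}H^{-(d-1)/2}\Big)+C_{\delta,H}\Big(\sum_{z\text{ marginal}}\Xi_k(z,\omega_i)+R^{d-2}\Big).
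\]
Let ${\cal R}$ be the sum, over all non-inner facets, of one plus the volume of the cap cut off. We have shown that
\begin{equation}\label{faces}
\Big|f_j(Q)-\sum_i\sum_z\xi_j(z,\omega_i)\Big|\le\sum_i{\cal E}_i+2^d{\cal R}.
\end{equation}
Since $f_k(P)<\infty$, Lemma \ref{bounded} and dominated convergence give
\begin{equation}\label{error}
R^{-(d-1)}\E{\cal E}_i\le e(H)+C_{\delta,H}/R,\qquad \lim_{H\to\infty}e(H)=0,
\end{equation}
where $e(H)$ does not depend on $\delta$ or $R$.

The caps of the facets cover $L\setminus Q$. So Lemma \ref{barrier} also gives
\begin{equation}\label{volume}
D\le\sum_i\int_{\La_R}\big(b(v,\omega_i)+5\delta\big)\,dv+{\cal R}.
\end{equation}

\noindent{\bf 5.4. The remaining facets.} The auxiliary points consist of a Poisson process and independent points in disjoint boxes, with total intensity at most $C_\delta$. The expected number of $d$-element sets of auxiliary points in a set $B$ is thus at most $(C_\delta\Vol B)^d$.

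Suppose first that a non-inner facet cuts off a cap with volume in $[2^j,2^{j+1}]$, where $j\ge j_1$. The cap contains a witness of level $2^j$ with no point of the configuration in its interior. The vertices of the facet lie in the rest of the corresponding collector. The sets $A_iZ\cap L$ lie in a wet part whose level depends only on $H$. So, if $T_1$ is large, these witnesses lie in the filler region. By independence, the expected contribution of such facets to ${\cal R}$ is at most
\[
C M\sum_{j\ge j_1}2^{j}(C_\delta2^j)^d\,e^{-c2^j}=:e_\delta(T_1)M,
\]
and $e_\delta(T_1)\to0$ as $T_1\to\infty$.

Now suppose that the cap has volume less than $T_1$. Enlarge it to volume $T_1$ by a parallel shift. Let $\La''$ be obtained from $\La_R$ by removing a margin of large width, depending only on $H$ and $T_1$. We claim that the enlarged cap misses every set $A_i(\La''\times[-1,a_{2T_1}+1])$.

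Otherwise, by (F2), it is cut off by a grain and lies over points of $\La'$ at distance more than $2$ from $\partial\La'$. The facet is not inner, so its vertices have height less than $4\delta$. But the configuration has no such points over this part of $\La'$. This proves the claim.

The enlarged cap contains a witness of level $T_1$, and that witness lies in the set \eqref{outside} with $T=2T_1$. The witnesses are disjoint, so at most $(C_{H,T_1}/R+o(1))M$ of them lie there. Counting $d$-element sets in their collectors, we conclude that
\begin{equation}\label{rest}
\E{\cal R}\le\big(e_\delta(T_1)+C_{\delta,H,T_1}/R+o(1)\big)M,
\end{equation}
the expectation being taken on the event fixed in Section 5.1.

\medskip
\noindent{\bf 5.5. Proof of Proposition \ref{lower}(a).} Let $\eta>0$ be small compared with $\eps$. Choose $\delta$, $H$, $T_1$ and $R$ in turn so that each error term in \eqref{entropy}, \eqref{error} and \eqref{rest} is at most $\eta$, and $|\La'|\ge(1-\eta)R^{d-1}$.

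The main sums in \eqref{faces} and \eqref{volume} have i.i.d.\ integrable terms. After division by $M$ they converge in probability to $f_j(P)|\La'|/R^{d-1}$ and $D(P)+5\delta$, respectively. Apply Markov's inequality to the error terms. The event in (a) then has $\nu$-probability at least $1-C\eta/\eps-o(1)$. Also $\Ent(\nu|\pi)\le(\ent(P)+C\eta)M$. Use (E3) and let $\eta\to0$. \qed

\noindent{\bf 5.6. Proof of Proposition \ref{lower}(b).} The cyclic $d$-polytope with $\ell+d$ vertices has $(c+o(1))\ell^s$ faces of dimension $k$, with $s\ge2$ as in \eqref{anom}; see \cite{Zi}. We may assume $\gamma>f_k(P)$. Choose $\ell=O(M^{1/s})$ so that this number is $(\gamma-f_k(P)+o(1))M$. We will replace the sample points of the first block by a small copy of this polytope.

Put $q_0(t):=\prod_{i=1}^d(t-i)$. For $1\le j\le d$, let $q_j(t)$ be either $q_0(t)/(t-j)$ or its product with $2t-2d-1$, whichever is positive at $t=j$. These polynomials form a basis of the polynomials of degree at most $d$, and all of them are positive for $t\ge d+1$.

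Given a simplex with vertices $e_0,\dots,e_d$, consider the points with barycentric coordinates $q_j(t)/\sum_iq_i(t)$, for $t=1,\dots,\ell+d$. They form an admissible projective image of points on the moment curve, so they span a cyclic polytope. The first $d$ points are $e_1,\dots,e_d$. The other $\ell$, which we call cluster points, are interior to the simplex. All coordinates are rational with denominators $O(\ell^d)$. Hence the combinatorial type, and the fact that the cluster points are interior, survive perturbations of size $\la^{-C}$.

Take $e_1,\dots,e_d$ at height $5\delta$, over a regular simplex of circumradius $\sqrt\delta$ at the center of $\La'$. Take $e_0$ at a small fixed vertical distance $\eta'$ below their centroid. As sample points of the first block, use independent uniform points in balls of radius $\la^{-C}$ around the $\ell+d$ points just constructed. This block has relative entropy $O(\ell\log\la)=o(M)$.

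Consider a hyperplane supporting the cyclic polytope at a cluster point, with barycentric coordinates $z_0,\dots,z_d$. That point lies strictly below the relative interior of ${\rm conv}(e_1,\dots,e_d)$, so the outer side of the hyperplane is a grain. If the hyperplane passes at vertical distance $t_j\ge0$ below $e_j$, then
\[
\sum_{j\ge1}(z_j+z_0/d)\,t_j=z_0\eta',
\]
and so $t_j\le d\eta'$. The same holds, up to a constant factor, after perturbation. For small $\eta'$ the cap is therefore close to the one bounded by the hyperplane through $e_1,\dots,e_d$. It lies in $Z$ and contains no auxiliary point.

Thus $Q$ and the cyclic polytope have the same faces through each cluster point. The first block has only $O(1)$ other points. Its inner facets therefore contribute $(\gamma-f_k(P)+o(1))M$ to $f_k(Q)$. The other blocks and the bound \eqref{rest} are unaffected, and (b) follows as in Section 5.5. \qed

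To obtain \eqref{anom}, use this one block with $\ell$ a large multiple of $M^{1/s}$, put filler everywhere else, and apply (E3).

\section{Proof of main results}

\noindent{\bf 6.1. Proof of Theorem \ref{T1}.} The events $E_\eps(x,y)$ bound the volume only from above. We first use them to measure sets with respect to $\mu$, and then pin the volume down by a homothety.

Let $\theta>0$. Passing from intensity $\la$ to intensity $\theta\la$ multiplies $\mu$ by $\theta^N$, $D$ by $\theta$, and $M$ by $\theta^\beta$. By \eqref{density}, the probability at intensity $\theta\la$ of the set of polytopes $E=E_\eps(x,y)$ is $\int_E\theta^Ne^{-\theta D}d\mu$. On $E$ we have $0\le D\le(y+\eps)M$.

Apply Theorem \ref{var} at intensity $\theta\la$. Both the upper and the lower limit of $M^{-1}\log\mu(E_\eps(x,y))$, as $\la\to\infty$ and then $\eps\downarrow0$, lie in $[S_\theta,S_\theta+\theta y]$, where
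\[
S_\theta(x,y):=-x\log\theta-\theta^\beta J(\theta^{-\beta}x,\theta^{1-\beta}y).
\]
Letting $\theta\to0$ shows that the two limits agree. Their common value is
\[
S(x,y)=\lim_{\theta\to0}S_\theta(x,y).
\]
So $S$ is concave and depends only on $d$. By its definition it is upper semicontinuous and non-decreasing in $y$. It is bounded above by \eqref{barany}. The change of intensity also gives
\begin{equation}\label{scaling}
S(\theta^\beta x,\theta^{\beta-1}y)=\theta^\beta\big(S(x,y)-x\log\theta\big),\qquad\theta>0 .
\end{equation}

Put $I(x,y):=y-S(x,y)$ and $F_\eps:=\{|N/M-x|\le\eps,\ |D/M-y|\le\eps\}$. By \eqref{density},
\[
\PP[F_\eps]\le e^{-(y-\eps)M}\mu(E_\eps(x,y)).
\]

For the reverse bound, split $E_\eps(x,y)$ according to the value of $D$. For some $y'\in[0,y]$, the part where $y'\le D/M\le y'+\eps$ carries at least a fraction $(2+y/\eps)^{-1}$ of the $\mu$-measure. Apply to this part a homothety with center in $L$ and volume ratio $r:=1-(y-y')M/\la$. It preserves convex position and changes $D$ into $rD+(y-y')M$. So the image lies in $F_\eps$ for large $\la$. The measure $\mu$ is multiplied by $r^N=e^{-o(M)}$, since $M/\la\to0$. Hence
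\[
\PP[F_\eps]\ge e^{-(y+\eps+o(1))M}\mu(E_\eps(x,y)).
\]
These local estimates give the weak LDP with rate function $I$ \cite[Theorem 4.1.11]{DZ}. The exponential tightness \eqref{tight} upgrades it to the full LDP and shows that $I$ is good \cite[Lemma 1.2.18]{DZ}.

A good rate function has a zero, say $(x,y)$. Since $F_\eps\subset E_\eps(x,y)$, we have $J(x,y)=0$. The infimum defining $J$ is attained, necessarily at $P_0$, so $x=c_0$. By \eqref{scaling} and $S(x,y)=y$,
\[
I(\theta^\beta x,\theta^{\beta-1}y)=\theta^{\beta-1}y-\theta^\beta(y-x\log\theta).
\]
This is non-negative and vanishes at $\theta=1$. Its derivative there is $x-y$, so $y=x$. \qed

\noindent{\bf 6.2. Proof of Theorem \ref{T2}.} Put $\sigma(u):=S(1,u)$. Then \eqref{form} is \eqref{scaling} with $\theta=x^{-1/\beta}$. A non-empty configuration in $\{h\ge0\}$ has a vertex, as one sees by raising a grain until it touches a point. So $f_0(P)=0$ forces $D(P)=\infty$, and $I(0,y)=\infty$.

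To find the domain of $\sigma$ we may take $K$ to be a ball. The Poisson statements do not depend on the normalization of volume, so we use the unit ball, without dilation. By \eqref{gruber}, for $u<u_*$ the event $E_\eps(1,u)$ is empty when $\eps$ is small and $\la$ is large. Thus $\sigma(u)=-\infty$.

Let $u>u_*$ and $r:=\la^{-1/(d+1)}$, so that both $r^{-(d-1)}$ and $\la r^2$ are of order $M$. By \eqref{gruber}, for some $\eps'>0$ there are at most $(1-\eps')M$ points on the sphere whose convex hull has normalized defect volume at most $(u-\eps')M$. Add an $(r/\eps)$-net of the sphere, with $\eps<1$ so small that the net has at most $\eps'M$ points. Call the resulting set $X$.

For small $\eta>0$, let $X'$ be a maximal $3\eta r$-separated subset of $X$. The sets
\[
U_p:=\{z:\ |z-p|\le\eta r,\ 1-\eta^2r^2\le|z|\le1\},\qquad p\in X',
\]
are disjoint and have volume of order $\eta^{d+1}/\la$. With probability at least $e^{-C_{\eps,\eta}M}$, each contains exactly one Poisson point and there is no other point with $|z|\ge1-r^2/\eps^2$.

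Assume this event occurs. Let $w$ be a unit vector and $p\in X$ the point nearest to it, so that $|p-w|\le r/\eps$. One of the chosen Poisson points $z$ satisfies $|z-p|\le4\eta r$. From $2\langle z,w\rangle=|z|^2+1-|z-w|^2$ we get
\[
\langle z,w\rangle\ge\langle p,w\rangle-13\eta r^2/\eps .
\]
For small $\eta$, the convex hull of the chosen points therefore contains both the ball of radius $1-r^2/\eps^2$ and $(1-C\eta r^2/\eps)\,{\rm conv}X$. Hence $f_0(K_\la)\le M$ and $D_\la\le uM$. By Theorem \ref{T1}, $I$ is finite somewhere in $[0,1]\times[0,u]$. Then \eqref{form} and monotonicity give $\sigma(u)>-\infty$.

It remains to read off the asymptotics. We have
\[
I_0(x)=\beta^{-1}x\log x+\inf_u\big(ux^{-2/(d-1)}-x\sigma(u)\big).
\]
For lower bounds use $u\ge u_*$ and $\sigma\le\sigma_\infty$. For upper bounds fix $u$ close to $u_*$ when $x\to0$, and fix $u$ large when $x\to\infty$. Next,
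\[
I_V(y)=y-\sup_{x>0}\big(x\sigma(x^{2/(d-1)}y)-\beta^{-1}x\log x\big).
\]
As $y\to\infty$, the supremum increases to $\sup_x(x\sigma_\infty-\beta^{-1}x\log x)=\beta^{-1}e^{\beta\sigma_\infty-1}$. As $y\to0$, only $x\ge(u_*/y)^{(d-1)/2}$ contributes, and we may choose $x=(u/y)^{(d-1)/2}$ for any fixed $u>u_*$. These give the two remaining formulas. \qed

\noindent{\bf 6.3. Proof of Theorem \ref{T3}.} Define the convex non-increasing function
\[
I_k(\gamma):=\inf\{\ent(P):\ P\in\S,\ f_k(P)\le\gamma\}.
\]
Proposition \ref{lower}(b) gives the LDP lower bound for open sets. Suppose that
\[
\lim_{\eps\downarrow0}\limsup_{\la\to\infty}M^{-1}\log\PP[f_k(K_\la)\le(\gamma+\eps)M]=-\alpha>-\infty .
\]
By \eqref{tight} we may add the condition $N+D\le tM$ for some large $t$. After subdividing the range of $N/M$ and passing to a diagonal sequence, we may also assume $N=(x+o(1))M$ for some $x$. Proposition \ref{upper} then yields $P\in\S$ with $f_k(P)\le\gamma$ and $\ent(P)\le\alpha$.

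Together with the lower bound, this shows that the displayed limit equals $-I_k(\gamma)$ and that the infimum is attained when finite. So $I_k$ is right continuous, hence lower semicontinuous. It vanishes exactly when $P_0$ is admissible, that is, when $\gamma\ge c_k$.

The LDP upper bound is trivial for a closed set which meets $[c_k,\infty)$. Any other non-empty closed set has a largest element $\gamma$, and the bound follows from the displayed limit.

Finally, let $\gamma>0$ and choose $\theta\in(0,1)$ with $(c_k+1)\theta^\beta<\gamma$. Apply Proposition \ref{lower}(a) to $P_0$ at intensity $\theta\la$. With probability $e^{-o(M)}$, the hull at that intensity has at most $\gamma M$ faces of dimension $k$, and $D=O(M)$. On this event, the density of the hull at intensity $\la$ with respect to that at intensity $\theta\la$ is $\theta^{-N}e^{-(1-\theta)D}\ge e^{-C_\theta M}$. Thus $I_k(\gamma)<\infty$. \qed

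\noindent{\bf 6.4. Proof of Theorem \ref{T4}.} On $\{N+D\le tM\}$, the ratio of the densities \eqref{density} and \eqref{bindensity} is $\exp(O_t(M^2/n))=e^{o(M)}$. By \eqref{tight}, the complement has probability at most $e^{(C-t)M}$ in both models. Letting $t\to\infty$ transfers all upper and lower large deviation bounds. \qed

\section{Appendix}

\noindent{\em Proof of Lemma \ref{cover}.} For $z\in{\rm int}L$, let ${\cal M}_z:=(L-z)\cap(z-L)$ be the centered Macbeath region. By convexity, if $p\in z+\tau{\cal M}_z$ with $\tau<1$, then
\begin{equation}\label{mac}
(1-\tau){\cal M}_z\subset{\cal M}_p\subset(1+\tau){\cal M}_z .
\end{equation}

Let $\Gamma=\{p\in L:\ s(p)\le w\}$ be a cap, where $s$ is affine with $\min_Ls=0$. Let $z$ be its centroid. The Minkowski--Radon inclusion $\Gamma-z\subset-d(\Gamma-z)$ gives $\Gamma\subset z+d{\cal M}_z$ and $w\ge(1+1/d)s(z)$. Since $s\le2s(z)$ on $z+{\cal M}_z$, we obtain
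\[
z+d^{-1}{\cal M}_z\subset\Gamma\subset z+d{\cal M}_z .
\]

Put $\tau:=1/(5d)$. Among the centroids of caps with volume in $[T,2T]$, choose a maximal family $\{z_l\}$ for which the sets $B_l':=z_l+\tau{\cal M}_{z_l}$ are disjoint. Put $B_l:=z_l+2d{\cal M}_{z_l}$. Both sets have volume of order $T$, and $B'_l\subset W_{2T}$. This bounds the number of pairs by $C\Vol(W_{2T})/T\le CT^{-\beta}M$.

A half-space containing $p\in B_l'$ contains half of $p+{\cal M}_p$. So \eqref{mac} shows that $B_l'$ misses $W_{cT}$.

Finally, let $\Gamma$ be a cap with volume in $[T,2T]$ and centroid $z$. By maximality, $z+\tau{\cal M}_z$ meets some $B_l'$. By \eqref{mac}, each of ${\cal M}_z$ and ${\cal M}_{z_l}$ is contained in $3/2$ times the other. Hence
\[
B_l'\subset z+4\tau{\cal M}_z\subset\Gamma\subset z+d{\cal M}_z\subset B_l .
\]
\qed

\noindent{\em Proof of Lemma \ref{charts}.} By a diagonal argument, it suffices to fix $R,\rho,\eps$ and to find, for all large $\la$, charts as required with $|mR^{d-1}/M-1|\le\eps$.

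Near each boundary point, use the direction toward the center of $B_0$ as the vertical. Then $\partial K$ is locally the graph of a convex function $\psi$, and nearby upward rays meet ${\rm int}B_0$. Finitely many such pieces cover $\partial K$. On each piece, affine surface area is $(\det\nabla^2\psi)^{1/(d+1)}du$, where $\nabla^2\psi$ is the Alexandrov second derivative.

Let $\eta>0$. By the theorems of Alexandrov and Egorov and inner regularity, there are finitely many disjoint compact subsets of the pieces which carry all but a fraction $\eta$ of $\Omega$ and have the following properties. Let $F\subset\R^{d-1}$ be the base of one of them. The second order Taylor expansion of $\psi$ holds uniformly at the points of $F$. There is a positive definite matrix $\Sigma$ with
\[
(1-\eta)\Sigma\le\nabla^2\psi\le(1+\eta)\Sigma\quad\text{on }F .
\]

For each such $F$, define $r$ by $\la r^{d+1}=(\det\Sigma)^{1/2}$, and tile $\R^{d-1}$ by translates of $r\Sigma^{-1/2}\La_R$. Each tile has volume $R^{d-1}\la^{-\beta}(\det\Sigma)^{-1/(d+1)}$. Since $F$ is compact, the total volume of the tiles meeting $F$ tends to $|F|$. Summing over the sets $F$, the number $m$ of these tiles is $(1+O(\eta)+o(1))M/R^{d-1}$.

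In each such tile choose $u\in F$. In Cartesian coordinates $(v,t)$, consider the volume preserving affine map
\[
(v,t)\mapsto\la^{1/d}\Big(u+r\Sigma^{-1/2}v,\ \ \psi(u)+r\langle\nabla\psi(u),\Sigma^{-1/2}v\rangle+r^2t\Big).
\]
On bounded sets, the preimage of $L$ is the epigraph of a function which differs from $|v|^2/2$ by at most $\eta|v|^2+o(1)$, uniformly in $u$. Compose this map with a bounded horizontal translation in the coordinates $(v,h)$, so that the tile corresponds to $\La_R$. If $\eta$ is small in terms of $R$ and $\rho$, the result is a $\rho$-chart for large $\la$.

For a single $F$, the images of $\La_R\times[-\rho,\rho]$ lie over disjoint tiles. For different sets $F$, they lie within distance $o(\la^{1/d})$ of the dilates of disjoint compact sets. They are therefore all disjoint. \qed

\noindent{\em Proof of Lemma \ref{add}.} Let $p_0$ be the density of $\nu_0$ with respect to $\pi_0$, and let $\zeta'$ be $\zeta$ together with the added points $X_1,\dots,X_n$. As a reference law for $(\zeta',X_1,\dots,X_n)$, sample $\zeta'$ from $\pi_0$ and choose each $X_l$ uniformly in $\zeta'\cap G_l$, using a dummy value if this set is empty. By the Mecke formula, the actual joint law has density
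\[
p_0(\zeta)\prod_l\frac{\zeta(G_l)+1}{\Vol(G_l)}
\]
with respect to the reference law. Relative entropy does not increase when the labels $X_l$ are forgotten. Jensen's inequality completes the proof. \qed

\end{document}
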